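\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\numberwithin{equation}{section}

\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ann}{\operatorname{ann}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\height}{\operatorname{height}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\grade}{\operatorname{grade}}
\newcommand{\cmdef}{\operatorname{cmdef}}
\newcommand{\gen}[1]{\langle{#1}\rangle}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
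\newcommand{\cO}{\mathcal{O}}
\newcommand{\Sy}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\kk}{\Bbbk}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\rH}{\widetilde{H}}
\newcommand{\cm}{Cohen-Macaulay}

\begin{document}

\title[Cohen-Macaulay invariants and bireflections]
{Cohen-Macaulay multiplicative invariants and bireflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a finite group $\G$ act on a lattice $L$. We show that the ring of
multiplicative invariants $\ZZ[L]^\G$ is {\cm} if and only if $\G$ is generated
by bireflections. This answers a question of Lorenz and supplies the converse.
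Over an arbitrary field $\kk$, we determine the {\cm} defect and the Serre
conditions of $\kk[L]^\G$ from the cohomology of certain orbit spaces of
spheres. Both results hold for all normal affine monoids in place of $L$.
We also prove Kemper's $3$-copies conjecture in every characteristic, with
optimal bounds for the defect, both for multiplicative invariants and in its
original form for polynomial invariants.
\end{abstract}

\maketitle

\section*{Introduction}

This article completes an investigation begun by Lorenz in \cite{Lo}. Let
$L\cong\ZZ^n$ $(n\ge1)$ be a lattice and let $\G$ be a finite subgroup of
$\GL(L)$. For any commutative ring $\kk$, the group $\G$ permutes the monomials
$\x^m$ $(m\in L)$ of the Laurent polynomial algebra $\kk[L]$. The problem is to
decide when the invariant algebra $\kk[L]^\G$ is {\cm}. The basic case is
$\kk=\ZZ$, since a positive answer there carries over to all {\cm} base rings.

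Put $V=L\otimes_\ZZ\RR$. An element $g\in\G$ is a \emph{bireflection} if its
fixed space $V^g$ has codimension at most $2$. The bireflections in a subgroup
$\cH\le\G$ generate a normal subgroup $\cH^{(2)}$, and $\cH$ is a
\emph{bireflection group} if $\cH=\cH^{(2)}$. The stabilizers $\G_m$ $(m\in L)$
will be called the \emph{isotropy groups}. Lorenz proved that if $\ZZ[L]^\G$
is {\cm} then all groups $\G_m/\G_m^{(2)}$ are perfect and, unless $\G=1$, some
$\G_m$ is not perfect. He asked whether all $\G_m$ must be bireflection groups.
In the other direction, he obtained the {\cm} property for some special classes
of bireflection groups. Our main result settles both directions. Recall that a
noetherian ring $B$ satisfies Serre's condition $(S_r)$ if
$\depth B_\fp\ge\min\{r,\height\fp\}$ for all primes $\fp$.

\begin{thmA}
The following are equivalent:
\begin{enumerate}
\item[(a)] $\ZZ[L]^\G$ is {\cm};
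\item[(b)] $\ZZ[L]^\G$ satisfies $(S_6)$;
\item[(c)] $\G$ is generated by bireflections;
\item[(d)] every isotropy group $\G_m$ is generated by bireflections.
\end{enumerate}
\end{thmA}

The number $6$ cannot be lowered; see \S\ref{SSS:sharp}. Theorem A is derived
from a criterion that is valid over every field. Fix a $\G$-invariant inner
product on $V$ and write $\Sph(\,\cdot\,)$ for the unit sphere. For $\cH\le\G$,
put
\[
V_\cH=(V^\cH)^\perp,\qquad c(\cH)=\dim V_\cH,\qquad
\Sigma_\cH=\Sph(V_\cH)/\cH .
\]
Reduced cohomology is denoted by $\rH^*$, with $\rH^{-1}(\emptyset;\kk)=\kk$.
The \emph{{\cm} defect} of $B$ is
$\cmdef B=\sup_\fp(\height\fp-\depth B_\fp)$.

\begin{thmB}
Let $\kk$ be a field and let $\cH$ run over the isotropy groups. Then
\[
\cmdef\kk[L]^\G=\max\{\,c(\cH)-1-i \mid \rH^i(\Sigma_\cH;\kk)\neq0\,\}.
\]
Moreover, $\kk[L]^\G$ satisfies $(S_r)$ if and only if
$\rH^i(\Sigma_\cH;\kk)=0$ for all $\cH$ and all $i<\min\{r,c(\cH)\}-1$.
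\end{thmB}

In fact, we will prove Theorems A and B with $\ZZ[M]^\G$ and $\kk[M]^\G$ in
place of $\ZZ[L]^\G$ and $\kk[L]^\G$, where $M$ is any $\G$-stable normal affine
monoid that generates the group $L$. For $\G=1$, this is Hochster's theorem
\cite{Ho}.

The closest earlier result concerns $M=\NN^n$. Blum-Smith and Marques \cite{BM}
showed that the polynomial invariants of a permutation group are {\cm} over all
fields precisely if the group is generated by transpositions, double
transpositions and $3$-cycles; see also \cite{Bl}. For sufficiency, they use the
Stanley-Reisner methods of Garsia and Stanton \cite{GS} and Reiner \cite{Re},
which give the topological condition of Theorem B as a sufficient condition when
$M=\NN^n$. They then verify this condition by a theorem of Lange \cite{La1} on
orbit spaces of real bireflection groups. We take the idea of using Lange's
theorem from them. That theorem rests on the classification of Lange and
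Mikhailova \cite{LM}, and it already yields the implication (c)$\Rightarrow$(d)
of Theorem A. It is not needed for Theorem B or for Theorem C below.

In a fixed characteristic $p$, Lorenz and Pathak \cite{LP} treated multiplicative
actions whose Sylow $p$-subgroup acts fixed-point-freely, as well as certain
groups with cyclic Sylow $p$-subgroups. For permutation invariants, Kemper
\cite{Ke3} computed the depth when $p^2$ does not divide $|\G|$, and Campbell and
Wehlau \cite{CW} gave an algorithm that finds the primes at which the {\cm}
property fails.

Lorenz deduced from his theorem that $\ZZ[L^{\oplus s}]^\G$ is not {\cm} if
$\G\ne1$ and $s\ge3$. This is an analog over $\ZZ$ of Kemper's $3$-copies
conjecture \cite[Vermutung 3.12]{Ke1} on the algebra $\cO(U^{\oplus s})$ of
polynomial functions on several copies of a modular representation $U$. We prove
the multiplicative statement for each prime separately, and we also prove the
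conjecture itself.

\begin{thmC}
Let $\kk$ be a field of characteristic $p>0$, let $\G$ be a finite group of
order divisible by $p$, and let $s\ge3$.
\begin{enumerate}
\item[(a)] If $L$ is a faithful $\G$-lattice then
$\cmdef\kk[L^{\oplus s}]^\G\ge(s-2)(p-1)$.
\item[(b)] If $U$ is a faithful finite-dimensional $\kk[\G]$-module then
$\cmdef\cO(U^{\oplus s})^\G\ge s-2$.
\end{enumerate}
In particular, neither invariant algebra is {\cm}.
\end{thmC}

Both bounds are attained for all $p$ and $s$; see \S\ref{SSS:copies}. The
conjecture was known for $p$-groups \cite{CGHSW} and, more generally, for groups
that are not generated by their elements of order prime to $p$ \cite{Ke2}.
Gordeev and Kemper \cite{GK} showed that the defect in (b) tends to infinity with
$s$. Our proof of (b) uses the cohomological obstruction of \cite{Ke2,LP,Lo} and
is independent of Theorems A and B.

Three observations underlie the proofs:
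\begin{itemize}
\item The complex that computes the local cohomology of a normal monoid algebra
can be chosen so that its $\G$-invariants compute the local cohomology of the
invariant algebra. This holds even when $|\G|$ is zero in $\kk$.
\item If $\cH$ is a minimal isotropy group with $\cH\neq\cH^{(2)}$, then
$\cH/\cH^{(2)}$ acts freely on a homology sphere. This produces cohomology in
degree $1$ or $3$, except possibly when $c(\cH)=4$. The rationality of $V$
excludes the exception.
\item If all elements of order $p$ in a modular linear group have the same fixed
space as the whole group, then the Sylow $p$-subgroups are elementary abelian and
intersect trivially. One can then write down a nonzero cohomology class of low
degree.
\end{itemize}

Section~\ref{S:cones} carries out the local cohomology computation.
Section~\ref{S:mult} contains the proof of Theorem B and the study of the spaces
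$\Sigma_\cH$. Theorems A and C are proved in Section~\ref{S:cm}, which ends with
some examples. Results are referred to by the number of their subsection.

\section{Finite Group Actions on Cones}\label{S:cones}

\subsection{}\label{SS:conesintro}
In this section, $\kk$ is a field and $\Lambda$ is a $\G$-lattice of rank at
least $2$. Let $C\subseteq\Lambda\otimes\RR$ be a $\G$-stable pointed rational
polyhedral cone with nonempty interior $C^\circ$. Let
$\deg\colon\Lambda\to\ZZ$ be a $\G$-invariant linear form that is positive on
$C\setminus\{0\}$, and put
\[
P=\{y\in C\mid\deg y=1\},\qquad R=\kk[C\cap\Lambda].
\]
Thus $P$ is a polytope and $R$ is a positively graded algebra. We write $\fm$ for
the homogeneous maximal ideal of $R^\G$. The letter $\ell$ will run over the
primitive integral linear forms that define the facets of $C$ and are
nonnegative on $C$.

For each nonempty face $F$ of $P$, let $w_F\in\Lambda$ be the sum of the
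primitive generators of the extremal rays of $\RR_{\ge0}F$. This point lies in the
relative interior of $\RR_{\ge0}F$, and $w_{g(F)}=g(w_F)$. In particular,
$w=w_P$ is a $\G$-fixed point of $C^\circ$.

\subsection{Visible facets}\label{SS:visible}
For $a\in\Lambda$, consider the $\G_a$-stable union of facets
\[
P_a=\{y\in P\mid \ell(y)=0\text{ for some $\ell$ with }\ell(a)<0\}.
\]
It is empty if $a\in C$, and it equals $\partial P$ if $a\in-C^\circ$.

\begin{lem}
If $a\notin C$ and $a\notin-C^\circ$ then $P_a/\G_a$ is contractible.
\end{lem}

\begin{proof}
For $y\in C$, put
\[
\tau(y)=\min\{-\ell(y)/\ell(a)\mid\ell(a)<0\},\qquad \rho(y)=y+\tau(y)a .
\]
The map $\rho$ is continuous and $\G_a$-equivariant. It sends $C$ to
$\RR_{\ge0}P_a$ and fixes $P_a$ pointwise. By hypothesis, the line $\RR a$ misses
$C^\circ$; so $\rho$ does not vanish on $C^\circ$. For $y\in P_a$ and $0<t\le1$,
the point $y_t=(1-t)y+tw$ lies in $C^\circ$. Hence
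$(y,t)\mapsto\rho(y_t)/\deg\rho(y_t)$ $(0\le t\le1)$ is a $\G_a$-equivariant
homotopy from the identity of $P_a$ to a constant map.
\end{proof}

\subsection{Local cohomology}\label{SS:local}
The next result is an equivariant form of the familiar computation for normal
monoid algebras; cf.~\cite[\S6.3]{BH}. We use chains of faces rather than faces,
because a group element that stabilizes a chain fixes the corresponding simplex
pointwise.

\begin{prop}
There are isomorphisms of graded vector spaces
\[
H^i_\fm(R^\G)\cong\bigoplus_a H^{i-1}(P/\G_a,\partial P/\G_a;\kk),
\]
where $a$ runs over a transversal for the $\G$-orbits in $-C^\circ\cap\Lambda$
and the summand for $a$ has degree $\deg a$. Multiplication by $\x^w$ is
surjective on $H^i_\fm(R^\G)$.
\end{prop}

\begin{proof}
For a nonempty face $F$ of $P$, put $R_F=R[\x^{-w_F}]\subseteq\kk[\Lambda]$. A
monomial $\x^a$ belongs to $R_F$ if and only if $\ell(a)\ge0$ for all $\ell$
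vanishing on $F$, that is, if and only if $F\not\subseteq P_a$. In particular,
$R_F\subseteq R_{F'}$ for $F\subseteq F'$.

Let $\Delta$ be the barycentric subdivision of $P$. Its $q$-simplices are the
chains $F_0\subsetneq\dots\subsetneq F_q$ of nonempty faces. Define
\[
K^0=R,\qquad
K^{q+1}=\bigoplus_{F_0\subsetneq\dots\subsetneq F_q}R_{F_q}\quad(q\ge0).
\]
This is a subcomplex of the augmented cochain complex of $\Delta$ with
coefficients in $\kk[\Lambda]$. The group $\G$ acts on $K$ by
$(gf)(\sigma)=g(f(g^{-1}\sigma))$, and $K^\G$ is a bounded complex of graded
$R^\G$-modules.

We first compute the cohomology of $K^\G$. The complex $K$ is $\Lambda$-graded,
and $g(K_a)=K_{g(a)}$. Therefore $K^\G$ is the direct sum of the complexes
$(K_a)^{\G_a}$, with one $a$ for each orbit in $\Lambda$. If $a\in C$ then $K_a$
is the augmented cochain complex of $\Delta$ over $\kk$. Otherwise, $K_a$ is the
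relative cochain complex of $(\Delta,P_a)$. In both cases, degrees are raised
by $1$. The $\G_a$-orbits of simplices are the cells of a CW-structure on
$P/\G_a$, and invariant cochains are cellular cochains of this quotient. Thus
\[
H^i\bigl((K_a)^{\G_a}\bigr)\cong
\begin{cases}
\rH^{i-1}(P/\G_a;\kk)&\text{if }a\in C,\\
H^{i-1}(P/\G_a,P_a/\G_a;\kk)&\text{if }a\notin C.
\end{cases}
\]
The space $P/\G_a$ is contractible, since $P$ is convex and has a $\G$-fixed
point. By Lemma~\ref{SS:visible}, only the elements $a\in-C^\circ$ contribute. So
$H^i(K^\G)$ is the direct sum displayed in the proposition. If $a\in-C^\circ$
then $a-w\in-C^\circ$ and $\G_{a-w}=\G_a$, and multiplication by $\x^w$ is an
equivariant isomorphism $K_{a-w}\to K_a$. Hence $\x^w$ acts surjectively on
$H^i(K^\G)$.

It remains to show that $H^i(K^\G)\cong H^i_\fm(R^\G)$ as graded $R^\G$-modules.
The cohomology of $K^\G$ lies in negative internal degrees, so it is
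$\fm$-torsion. Consequently, $\mathbf R\Gamma_\fm(K^\G)\to K^\G$ is a
quasi-isomorphism. For $q\ge0$, the module $(K^{q+1})^\G$ is a direct sum of
modules
\[
X=(R_F)^\cH=R^\cH[\x^{-w_F}],
\]
where $\cH$ is the stabilizer of a chain with largest member $F$. Since $R^\cH$
is finite over $R^\G$, some power of $\x^{w_F}$ lies in $\fm R^\cH$. Thus
$\x^{w_F}$ acts on $H^*_\fm(X)=H^*_{\fm R^\cH}(X)$ both bijectively and locally
nilpotently, which forces $H^*_\fm(X)=0$. It follows that the projection
$K^\G\to(K^0)^\G=R^\G$ becomes a quasi-isomorphism after applying
$\mathbf R\Gamma_\fm$. This proves the proposition.
\end{proof}

\subsection{Serre conditions}\label{SS:serre}
We recall a standard way of measuring depth.

\begin{lem}
Let $A\subseteq B$ be a finite extension of affine domains over $\kk$, with $A$
regular, and put $E^j=\Ext^j_A(B,A)$. Then $\cmdef B=\max\{j\mid E^j\ne0\}$.
Moreover, $B$ satisfies $(S_r)$ if and only if $\height\ann_AE^j\ge j+r$ for all
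$j>0$ with $E^j\neq0$.
\end{lem}

\begin{proof}
Let $\fq$ be a prime of $A$. All primes $\fp$ of $B$ over $\fq$ have the same
height as $\fq$, and the least value of $\depth B_\fp$ is
$\depth_{A_\fq}B_\fq$. By the Auslander-Buchsbaum formula, this depth equals
$\height\fq-\max\{j\mid E^j_\fq\ne0\}$. Both assertions follow.
\end{proof}

If $B$ is positively graded, we may choose $A$ and the $E^j$ to be graded. The
defect of $B$ is therefore attained at its homogeneous maximal ideal.

\section{Multiplicative Actions}\label{S:mult}

\subsection{}\label{SS:multintro}
We return to the notation of the Introduction. Fix a $\G$-stable rational
polyhedral cone $D\subseteq V$ with nonempty interior, and put
\[
M=D\cap L .
\]
These are exactly the $\G$-stable normal affine monoids generating $L$. The choice
$D=V$ gives $M=L$.

The pointwise stabilizer $\cH$ of any subset of $V$ is an isotropy group. Indeed,
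$V^\cH$ is spanned by $L^\cH$, and the spaces $V^g\cap V^\cH$ with $g\notin\cH$
are proper subspaces of $V^\cH$. The elements $m\in L$ with $\G_m=\cH$ are the
elements of $L^\cH$ outside these finitely many subspaces.

For any $\cH\le\G$, the space $\Sph(V)/\cH$ is the join of $\Sph(V^\cH)$ and
$\Sigma_\cH$. Hence, with any coefficients,
\begin{equation}\label{E:join}
\rH^{n-1-j}(\Sph(V)/\cH)\cong\rH^{c(\cH)-1-j}(\Sigma_\cH).
\end{equation}
Spheres will be triangulated by the barycentric subdivision of the boundary of an
invariant polytope. The stabilizer of a simplex then fixes it pointwise.

\subsection{Proof of Theorem B}\label{SS:proofB}
We prove the theorem for $\kk[M]^\G$. Choose a $\G$-stable rational polytope
$P_0\subseteq V$ having $0$ in its interior, and put $P=P_0\cap D$. Apply
Section~\ref{S:cones} to
\[
\Lambda=L\oplus\ZZ,\qquad C=\{(v,t)\mid t\ge0,\ v\in tP\},\qquad\deg(v,t)=t,
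\]
where $\G$ acts trivially on $\ZZ$ and $P$ is identified with $P\times\{1\}$.
With $B=R^\G$ and $z=\x^{(0,1)}$, we have
\begin{equation}\label{E:sandwich}
B\ \subseteq\ B[z^{-1}]=\kk[M]^\G[z^{\pm1}]\ \subseteq\
B[\x^{-w}]=\kk[\Lambda]^\G .
\end{equation}
Extend $\x^w$ to a homogeneous system of parameters of $B$, and let $A$ be the
polynomial algebra in $n+1$ variables that this system generates. Put
$E^j=\Ext^j_A(B,A)$. By graded local duality \cite[Theorem 3.6.19]{BH}, $E^j$ is
the graded dual of $H_\fm^{n+1-j}(B)$, up to a shift of the grading.

Proposition~\ref{SS:local} shows that $\x^w$ is a nonzerodivisor on each $E^j$.
Inverting $\x^w$ therefore affects neither the vanishing of $E^j$ nor the height
of its annihilator. By Lemma~\ref{SS:serre}, the outer rings in
\eqref{E:sandwich} have the same defect and satisfy the same conditions $(S_r)$.
Each ring in \eqref{E:sandwich} is a localization of the preceding one, so this
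also holds for the middle ring. Adjoining $z^{\pm1}$ changes neither the defect
nor $(S_r)$. Thus it suffices to prove the assertions for $B$.

Radial projection from a $\G$-fixed interior point identifies $(P,\partial P)$
equivariantly with the unit ball of $V$ and its boundary. By
Proposition~\ref{SS:local} and \eqref{E:join}, the Hilbert function of $E^j$ is a
shift of
\[
t\longmapsto\sum_m\dim_\kk\rH^{c(\G_m)-1-j}(\Sigma_{\G_m};\kk)\qquad(t>0),
\]
where $m$ runs over a transversal for the $\G$-orbits in $tP^\circ\cap L$. Let
$\cH$ be an isotropy group. The set $P^\circ\cap V^\cH$ is a nonempty bounded
open convex subset of $V^\cH$. By \S\ref{SS:multintro}, the number of
$m\in tP^\circ\cap L$ with $\G_m=\cH$ is therefore asymptotic to a positive
multiple of $t^{\,n-c(\cH)}$.

Let $\mathfrak I_j$ be the set of isotropy groups $\cH$ with
$\rH^{c(\cH)-1-j}(\Sigma_\cH;\kk)\ne0$. We conclude that $E^j\ne0$ if and only if
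$\mathfrak I_j\ne\emptyset$. In this case, $E^j$ has Krull dimension
$n+1-\min_{\cH\in\mathfrak I_j}c(\cH)$, that is,
\[
\height\ann_AE^j=\min_{\cH\in\mathfrak I_j}c(\cH).
\]
Lemma~\ref{SS:serre} now gives the formula for the defect. It also shows that
$(S_r)$ holds precisely if $c(\cH)\ge j+r$ whenever $j>0$ and
$\cH\in\mathfrak I_j$. With $i=c(\cH)-1-j$, this says that
$\rH^i(\Sigma_\cH;\kk)\ne0$ and $i<c(\cH)-1$ together imply $i\ge r-1$, as
asserted. \qed

\subsection{Free actions}\label{SS:free}
We collect the facts from group cohomology that will be needed.

\begin{lem}
Let $\cQ$ be a finite group, and let $Y$ be a finite $\cQ$-CW-complex in which
the stabilizer of each cell fixes that cell pointwise.
\begin{enumerate}
\item[(a)] Assume that all cell stabilizers have order invertible in the field
$\kk$ and that $\rH^i(Y;\kk)=0$ for $i<d$. Then $H^i(Y/\cQ;\kk)\cong H^i(\cQ,\kk)$
for $i<d$.
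\item[(b)] Assume that $\cQ$ acts freely and that $Y$ has dimension $d$ and the
integral homology of the $d$-sphere. Then all Sylow subgroups of $\cQ$ are cyclic
or generalized quaternion.
\item[(c)] If a Sylow $p$-subgroup of $\cQ$ is cyclic and nontrivial then
$H^{2p-3}(\cQ,\FF_p)\ne0$. If a Sylow $2$-subgroup is generalized quaternion then
$H^3(\cQ,\FF_2)\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The cellular chain modules of $Y$ are projective over $\kk[\cQ]$. Those of
degree at most $d$ form the beginning of a projective resolution of $\kk$.

(b) If $d$ is even then $|\cQ|$ divides $\chi(Y)=2$. If $d$ is odd then $\cQ$
acts trivially on $H_d(Y;\ZZ)$, by the Lefschetz fixed point theorem. Splicing
copies of the chain complex of $Y$ gives a periodic free resolution of $\ZZ$. Now
apply \cite[VI.9]{Br}.

(c) By Swan \cite{Sw}, the $p$-primary part of the Tate cohomology
$\widehat H^*(\cQ,\ZZ)$ is periodic, with period dividing $\pi=2(p-1)$ in the
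first case and $\pi=4$ in the second. Since $\widehat H^0(\cQ,\ZZ)$ has
$p$-torsion, so does $H^\pi(\cQ,\ZZ)$. The Bockstein sequence gives
$H^{\pi-1}(\cQ,\FF_p)\ne0$.
\end{proof}

\subsection{Bireflection groups}\label{SS:lange}
We use the following part of the main theorem of \cite{La1}.

\begin{thm}[Lange]
Let $\cN$ be a finite group of orthogonal transformations of $W=\RR^d$ that is
generated by elements whose fixed spaces have codimension at most $2$. Then
$W/\cN$ is a manifold, possibly with boundary.
\end{thm}

The image of a point $v\in W$ has a neighborhood in $W/\cN$ that is the open cone
over $\Sph(W)/\cN_v$. Taking local homology, we obtain for all $v\in W$:
\begin{equation}\label{E:lange}
\text{$\Sph(W)/\cN_v$ has the integral homology of a point or of a
$(d-1)$-sphere.}
\end{equation}

\subsection{Small ranks}\label{SS:small}
The following fact was observed in \cite[\S3.5.4]{Lo}, in rank $4$ by computer.
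We give a direct argument.

\begin{lem}
Let $\cH$ be a finite subgroup of $\GL_c(\QQ)$ with $c\le4$. If
$\cH/\cH^{(2)}$ is perfect then $\cH=\cH^{(2)}$.
\end{lem}

\begin{proof}
Suppose that $\cQ=\cH/\cH^{(2)}$ is perfect and nontrivial. By Minkowski's bound,
$|\cH|$ divides $2^7\cdot3^2\cdot5$. Burnside's $p^aq^b$-theorem shows that $5$
divides $|\cQ|$; so $5$ does not divide $|\cH^{(2)}|$. Let $g\in\cH$ have order
$5$. Then $c=4$, and we may identify $\QQ^4$ with $\QQ(\zeta)$ so that $g$ is
multiplication by a primitive fifth root of unity $\zeta$.

If the normalizer of $\gen g$ in $\cH$ centralizes $g$, then Burnside's transfer
theorem gives a normal subgroup of index $5$. It contains $\cH^{(2)}$, which is
impossible since $\cQ$ is perfect. As $\operatorname{Aut}\gen g$ is cyclic of
order $4$, it follows that $hgh^{-1}=g^{-1}$ for some $h\in\cH$.

Any such $h$ has the form $v\mapsto u\bar v$, and $h^2$ is multiplication by
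$u\bar u$. This is a positive real root of unity; so $h^2=1$. Multiplication by
$\zeta-\zeta^{-1}$ interchanges the two eigenspaces of $h$, which therefore both
have dimension $2$. Thus $h$ is a bireflection. The same applies to $gh$, whence
$g\in\cH^{(2)}$, a contradiction.
\end{proof}

\subsection{Isotropy groups}\label{SS:isotropy}
The passage to a free action in the next proof, and the use of cohomology in
degree $3$, follow Lange's work on homology manifolds \cite[\S3]{La2}, which
builds on Sjerve \cite{Sj}. Periodicity plays a similar role in
\cite[\S3.3]{Lo}.

\begin{prop}
Let $\cH$ be minimal among the isotropy groups that are not generated by
bireflections. Then $H^i(\Sigma_\cH;\FF_p)\neq0$ for some prime $p$ and some
$i\in\{1,3\}$ with $i<c(\cH)-1$.
\end{prop}

\begin{proof}
Put $c=c(\cH)$, $\cN=\cH^{(2)}$ and $\cQ=\cH/\cN\neq1$. Clearly $c\ge3$. For
$0\ne v\in V_\cH$, the group $\cH_v$ is the pointwise stabilizer of
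$V^\cH+\RR v$. So it is an isotropy group properly contained in $\cH$, and
minimality gives $\cH_v\le\cN$. Hence $\cQ$ acts freely on
$Y=\Sph(V_\cH)/\cN$, with quotient $\Sigma_\cH$. In particular, $|\cQ|$ divides
$\chi(Y)$, so $Y$ is not acyclic. By \eqref{E:lange} with $W=V_\cH$ and $v=0$,
the complex $Y$ has the integral homology of a $(c-1)$-sphere.
Lemma~\ref{SS:free}(a) yields
\[
H^i(\Sigma_\cH;\FF_p)\cong H^i(\cQ,\FF_p)\qquad(i<c-1).
\]
If $\cQ$ is not perfect, we may take $i=1$ and a suitable $p$.

Assume that $\cQ$ is perfect. The space $V_\cH$ is spanned by the lattice vectors
$h(m)-m$ $(h\in\cH,\ m\in L)$, so $\cH$ acts on it by a faithful rational
representation. Lemma~\ref{SS:small} gives $c\ge5$. Let $p$ be the least prime
dividing $|\cQ|$. A Sylow $p$-subgroup of $\cQ$ cannot be cyclic, for otherwise
$\cQ$ would have a normal $p$-complement and hence a nontrivial cyclic quotient.
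By Lemma~\ref{SS:free}(b), it is generalized quaternion and $p=2$. Now
Lemma~\ref{SS:free}(c) allows us to take $i=3$.
\end{proof}

\section{The {\cm} Property}\label{S:cm}

\subsection{Base rings}\label{SS:base}
The orbit sums of monomials form a basis of $\kk[M]^\G$ over any commutative ring
$\kk$. Thus $\kk[M]^\G=\kk\otimes_\ZZ\ZZ[M]^\G$. Part (a) of the next lemma and
Theorem B together decide the {\cm} problem over all noetherian base rings;
cf.~\cite[Lemma 3.2]{Lo}.

\begin{lem}
\begin{enumerate}
\item[(a)] Let $\kk$ be noetherian. Then $\kk[M]^\G$ is {\cm} if and only if
$\kk$ is {\cm} and $\FF_p[M]^\G$ is {\cm} for all primes $p$ that are not
invertible in $\kk$.
\item[(b)] $\ZZ[M]^\G$ satisfies $(S_{r+1})$ if and only if all $\FF_p[M]^\G$
satisfy $(S_r)$.
\end{enumerate}
\end{lem}

\begin{proof}
By Theorem B, the defect over a field depends only on its characteristic. It is
zero if $|\G|$ is invertible in the field, because then the cohomology of
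$\Sigma_\cH$ embeds into that of $\Sph(V_\cH)$. Since $\kk[M]^\G$ is free over
$\kk$, it is {\cm} precisely if $\kk$ and all fibres are
\cite[Theorem 2.1.7]{BH}. This gives (a).

For (b), put $B=\ZZ[M]^\G$. If a prime $\fp$ of $B$ meets $\ZZ$ trivially then
$B_\fp$ is a localization of $\QQ[M]^\G$, and so it is {\cm}. If $\fp$ contains a
prime number $p$, then passing from $B_\fp$ to $B_\fp/pB_\fp$ lowers both depth
and dimension by exactly $1$.
\end{proof}

\subsection{Proof of Theorem A}\label{SS:proofA}
Again, we treat $\ZZ[M]^\G$. The implications (a)$\Rightarrow$(b) and
(d)$\Rightarrow$(c) are trivial, the latter because $\G=\G_0$.

(b)$\Rightarrow$(d): By Lemma~\ref{SS:base}(b), all $\FF_p[M]^\G$ satisfy
$(S_5)$. Theorem B gives $\rH^i(\Sigma_\cH;\FF_p)=0$ for all isotropy groups
$\cH$, all $p$, and all $i\le3$ with $i<c(\cH)-1$. In view of
Proposition~\ref{SS:isotropy}, all isotropy groups are generated by
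bireflections.

(c)$\Rightarrow$(a): By \eqref{E:lange}, we have $\rH^i(\Sph(V)/\G_m;\FF_p)=0$
for all $m\in L$, all $p$, and all $i<n-1$. By \eqref{E:join} and Theorem B, all
$\FF_p[M]^\G$ are {\cm}. Lemma~\ref{SS:base}(a) finishes the proof. \qed

\subsection{Proof of Theorem C(a)}\label{SS:proofCa}
Choose $g\in\G$ of order $p$ with $\dim V^g$ as large as possible. Let $\cH$ be
the pointwise stabilizer of $V^g$, and put $c=c(\cH)$. The minimal polynomial of
$g$ on $V_\cH$ is the $p$-th cyclotomic polynomial; so $c\ge p-1$. Every element
of order $p$ in $\cH$ has fixed space $V^g=V^\cH$. Hence a Sylow $p$-subgroup of
$\cH$ acts freely on $\Sph(V_\cH)$, and it is cyclic or generalized quaternion.
In the second case $c\ge4$, because only cyclic groups act freely and
orthogonally on spheres of dimension at most $2$. In either case,
Lemma~\ref{SS:free}(c) gives $H^i(\cH,\kk)\ne0$ for some $i$ with
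$0<i\le2c-1<sc-1$.

The group $\cH$ is also an isotropy group for $L^{\oplus s}$. The corresponding
sphere is $\Sph(V_\cH^{\oplus s})$, of dimension $sc-1$, and its points have
stabilizers in $\cH$ of order prime to $p$. By Lemma~\ref{SS:free}(a), its orbit
space has nonzero cohomology in degree $i$. Theorem B now gives
\[
\cmdef\kk[L^{\oplus s}]^\G\ge sc-1-i\ge(s-2)c\ge(s-2)(p-1),
\]
as asserted. \qed

\subsection{Cohomology of linear groups}\label{SS:linear}
We now turn to polynomial invariants. Let $U$ be a finite-dimensional vector space
over a field $\kk$ of characteristic $p$, and let $\G\le\GL(U)$ be a finite group
of order divisible by $p$.

\begin{prop}
Assume that $U^g=U^\G$ for all $g\in\G$ of order $p$, and put $c=\dim U/U^\G$.
\begin{enumerate}
\item[(a)] $H^i(\G,\kk\oplus U^*)\ne0$ for some $i$ with $0<i\le2c$.
\item[(b)] If $c=1$ then $H^1(\G,\kk\oplus(U^*\otimes U^*))\ne0$.
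\end{enumerate}
\end{prop}

\begin{proof}
Let $\cP$ be a Sylow $p$-subgroup of $\G$ and let $\cN$ be its normalizer. Note
that $U^g=U^\G$ for all $1\ne g\in\cP$, since a power of $g$ has order $p$.

We begin with the structure of $\cP$. Choose $v\in U\setminus U^\G$ whose image
in $U/U^\G$ is fixed by $\cP$. Then $g\mapsto g(v)-v$ is an injective homomorphism
$\cP\to U^\G$. Hence $\cP$ is elementary abelian.

For $1\ne g\in\cP$, put $F_j(g)=\Ker(g-1)^j\subseteq U$. Let $h\in\G$ commute
with $g$. Since $(g-1)^jF_{j+1}(g)\subseteq U^g=U^\G$, we have
\begin{equation}\label{E:lower}
(h-1)F_{j+1}(g)\subseteq F_j(g)\qquad(j\ge0).
\end{equation}
So $h$ is unipotent, and the centralizer of $g$ is a $p$-group. It must equal
$\cP$. Therefore distinct Sylow $p$-subgroups intersect trivially, and the stable
element theorem \cite[III.10.3]{Br} gives
\begin{equation}\label{E:TI}
H^i(\G,X)\cong H^i(\cP,X)^\cN\qquad(i>0)
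\end{equation}
for every $\kk[\G]$-module $X$. For $1\ne h\in\cP$, \eqref{E:lower} also gives
$F_j(g)\subseteq F_j(h)$. By symmetry, $F_j=F_j(g)$ does not depend on $g$, and
so it is $\cN$-stable. Define $e$ by
\[
U^\G=F_1\subsetneq F_2\subsetneq\dots\subsetneq F_{e+1}=U .
\]
Then $1\le e\le c$. Also $e\le p-1$, because $(g-1)^p=0$.

(a) Put $W=(U/U^\G)^*$ and $T=(U/F_e)^*$. Then $T\subseteq W\subseteq U^*$, and
$\cP$ acts trivially on $T$. Fix $1\ne g\in\cP$ and $x\in U^*$ with
$x\circ(g-1)^e\ne0$. For $g_1,\dots,g_e\in\cP$, define
\[
\varphi(g_1,\dots,g_e)=x\circ(g_1-1)\cdots(g_e-1).
\]
By \eqref{E:lower}, the operator $(g_1-1)\cdots(g_e-1)$ kills $F_e$ and maps $U$
into $U^\G$, and products of $e+1$ such factors vanish. Hence $\varphi$ has values
in $T$ and is additive in each variable. It is $\cN$-equivariant, since $\cN$
acts trivially on $U^\G$. We may therefore view $\varphi$ as an $\cN$-invariant
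element of $H^1(\cP,\FF_p)^{\otimes e}\otimes_{\FF_p}T$.

Let $\beta$ be the Bockstein homomorphism. Applying the map
$t_1\otimes\dots\otimes t_e\mapsto\beta(t_1)\cdots\beta(t_e)$ to $\varphi$, we
obtain an $\cN$-invariant class in
\[
H^{2e}(\cP,\FF_p)\otimes_{\FF_p}T=H^{2e}(\cP,T).
\]
Let $\eta\in H^{2e}(\cP,W)^\cN$ be its image. The restriction of $\eta$ to
$\gen g$ is $\beta(t)^e\otimes\varphi(g,\dots,g)$, where
$t\in H^1(\gen g,\FF_p)$ is defined by $t(g)=1$. Under the periodicity
isomorphism
\[
H^{2e}(\gen g,W)\cong W^g/(g-1)^{p-1}W,
\]
this restriction is represented, up to sign, by $\varphi(g,\dots,g)\neq0$. But
$(g-1)^{p-1}W=0$, because $(g-1)^e$ kills $U/U^\G$ and $e\le p-1$. So
$\eta\ne0$, and \eqref{E:TI} gives $H^{2e}(\G,W)\ne0$.

The sequence
\[
H^{2e-1}(\G,(U^\G)^*)\longrightarrow H^{2e}(\G,W)\longrightarrow H^{2e}(\G,U^*)
\]
is exact, and $\G$ acts trivially on $(U^\G)^*$. Thus $H^{2e-1}(\G,\kk)\ne0$ or
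$H^{2e}(\G,U^*)\neq0$. Since $1\le e\le c$, this proves (a).

(b) Here $(U/U^\G)^*=\kk y$, and $\G$ acts on $y$ by a character $\lambda$. The
kernel of $\lambda$ is unipotent and its image has order prime to $p$. So
$\G=\cP\rtimes\cC$, with $\lambda$ faithful on $\cC$. If $\cC=1$ then
$H^1(\G,\kk)=\Hom(\cP,\kk)\ne0$.

Assume that $\cC\neq1$. Then $U^*=Z\oplus\kk y$ with $Z=(U^*)^\cC$. For $g\in\cP$
and $x\in Z$, write $g(x)=x+\theta_g(x)y$. The form $\theta_g\in Z^*$ is additive
in $g$, and $\theta_{\gamma g\gamma^{-1}}=\lambda(\gamma)\theta_g$ for
$\gamma\in\cC$. Fix $x\in Z$ so that $\theta_g(x)\neq0$ for some $g$. The tensor
$x\otimes y-y\otimes x$ is fixed by $\cP$, and $\cC$ acts on it by $\lambda$.
Hence
\[
f(g)=\theta_g(x)\,(x\otimes y-y\otimes x)
\]
is a $\cC$-equivariant $1$-cocycle on $\cP$. By \eqref{E:TI}, it suffices to show
that $f$ is not a coboundary in $U^*\otimes U^*$.

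Suppose that $f(g)=g(b)-b$ for all $g\in\cP$. By averaging, we may assume that
$b$ is fixed by $\cC$; so $b\in(Z\otimes Z)\oplus\kk(y\otimes y)$. As
$y\otimes y$ is fixed by $\cP$, we may further assume that $b\in Z\otimes Z$.
Comparing the components of $f(g)$ and $g(b)-b$ in $y\otimes Z$ and in
$\kk(y\otimes y)$ gives
\[
(\theta_g\otimes1)(b)=-\theta_g(x)x
\qquad\text{and}\qquad
(\theta_g\otimes\theta_g)(b)=0 .
\]
Applying $\theta_g$ to the first equation, we find that $\theta_g(x)^2=0$ for all
$g$. This contradicts the choice of $x$.
\end{proof}

\subsection{Proof of Theorem C(b)}\label{SS:proofCb}
Put $R=\cO(U^{\oplus s})$. Field extensions do not change the defect, so we may
assume that $\kk$ is algebraically closed. Choose $g\in\G$ of order $p$ with
$\dim U^g$ as large as possible. The pointwise stabilizer $\cH$ of $U^g$ is the
stabilizer of a general point $v\in(U^g)^{\oplus s}$.

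By a result of Kemper \cite{Ke4}, $\cmdef R^\cH\le\cmdef R^\G$. Indeed, the map
$U^{\oplus s}/\cH\to U^{\oplus s}/\G$ is \'etale at the image of $v$, translation
by $v$ commutes with $\cH$, and the defect of $R^\cH$ is attained at the origin.
Replacing $\G$ by $\cH$, we may assume that the hypothesis of
Proposition~\ref{SS:linear} is satisfied. Let $c=\dim U/U^\G$.

The modules $\kk$, $U^*$ and $U^*\otimes U^*$ are direct summands of $R$. Thus
there is a least $j>0$ with $H^j(\G,R)\ne0$. We have $j\le2c$, and $j=1$ if
$c=1$. Choose $0\ne\xi\in H^j(\G,R)$ and put $\fa=\ann_{R^\G}(\xi)$. We use two
known facts, which apply because $R$ is {\cm} and noetherian over $R^\G$.
\begin{itemize}
\item By minimality of $j$, every $R^\G$-regular sequence in $\fa$ has length at
most $j+1$, that is, $\grade\fa\le j+1$. See \cite[Proposition 3.3]{LP} and
\cite[\S1.4]{Lo}.
\item There is a subgroup $\cK\le\G$ such that $\xi$ has nonzero restriction to
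$\cK$ and $\height\fa\ge\height I$, where $I$ is the ideal of $R$ generated by
all $h(f)-f$ with $h\in\cK$ and $f\in R$. See \cite[Lemma 1.3]{Lo}.
\end{itemize}
Since $H^j(\cK,R)\ne0$, the order of $\cK$ is divisible by $p$; so $U^\cK=U^\G$.
The ideal $I$ defines $(U^\cK)^{\oplus s}$ and therefore has height $sc$. Choose
a prime $\fp\supseteq\fa$ with $\depth(R^\G)_\fp=\grade\fa$; see
\cite[Proposition 1.2.10]{BH}. Then
\[
\cmdef R^\G\ge\height\fp-\depth(R^\G)_\fp\ge sc-j-1 .
\]
If $c=1$, the right hand side is $s-2$. If $c\ge2$, it is at least
$(s-2)c-1\ge2(s-2)-1\ge s-2$. \qed

\subsection{Remarks and examples}\label{SS:remarks}

\subsubsection{The condition $(S_6)$}\label{SSS:sharp}
The binary icosahedral group $\G=\SL_2(\FF_5)$ acts on a lattice $L$ of rank $8$
so that $\G_m=1$ for all $m\ne0$; see \cite[\S2.3]{Lo}. This group is perfect and
has trivial Schur multiplier. Hence $H^i(\Sigma_\G;\FF_p)=0$ for $i=1,2$ and all
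$p$, by Lemma~\ref{SS:free}(a). Theorem B and Lemma~\ref{SS:base}(b) show that
$\ZZ[L]^\G$ satisfies $(S_5)$. It is not {\cm}, since $\G^{(2)}=1$.

The action of $\G\times\{\pm1\}$ on $L\oplus\ZZ$ satisfies both of Lorenz's
necessary conditions, but this is not a bireflection group. So those conditions
are not sufficient.

\subsubsection{Cases left open by Lorenz}
A subgroup of index $2$ in a reflection group is a bireflection group. So its
multiplicative invariants over $\ZZ$ are {\cm}, as expected in
\cite[\S3.5.2]{Lo}. According to \cite[\S3.5.4]{Lo}, exactly $71$ of the $227$
rational classes of finite subgroups of $\GL_4(\ZZ)$ are not generated by
bireflections. By Theorem A, the other $156$ all have {\cm} invariants.

\subsubsection{Several copies}\label{SSS:copies}
By Theorem A, $\ZZ[L\oplus L]^\G$ is {\cm} if and only if $\G$ is generated by
reflections on $L$.

Let the symmetric group $\Sy_p$ act on $s\ge3$ copies of $\ZZ^p$, and let $\kk$
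have characteristic $p$. The only isotropy group of order divisible by $p$ is
$\Sy_p$ itself. It has $c(\Sy_p)=s(p-1)$, and its first nonzero cohomology over
$\kk$ in positive degree occurs in degree $2p-3$. By Theorem B and
Lemma~\ref{SS:free}(a), the defect is exactly $(s-2)(p-1)$. So Theorem C(a) is
sharp. For $M=\NN^{sp}$, we recover the value recorded in \cite[\S2]{Ke5}.

Now let $\G$ be cyclic of order $p$ and let $U$ be its $2$-dimensional
indecomposable module. By Ellingsrud and Skjelbred \cite{ES}, the algebra
$\cO(U^{\oplus s})^\G$ has depth $s+2$ for $s\ge2$. Its dimension is $2s$, so
Theorem C(b) is sharp as well.

\subsubsection{A single characteristic}
If $\G$ is a $p$-group, then Theorem A and Lemma~\ref{SS:base} show that
$\FF_p[L]^\G$ is {\cm} if and only if $\G$ is generated by bireflections. This
fails for general groups. Let $L$ be the ring of Hurwitz quaternions, with its
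unit group $\G\cong\SL_2(\FF_3)$ acting by left multiplication. The action on
$\Sph(V)$ is free, so $\G^{(2)}=1$. The orientable $3$-manifold $\Sigma_\G$ has
first homology group $\ZZ/(3)$. By Theorem B, $\FF_2[L]^\G$ is {\cm}, while
$\FF_3[L]^\G$ is not. For any given $\G$ and $p$, Theorem B reduces the question
to a finite computation in cellular cohomology. We do not have a purely group
theoretical description of all groups that pass this test for a fixed $p$.

\begin{thebibliography}{99}

\bibitem{Bl} B.~Blum-Smith, \emph{Two inquiries about finite groups and
well-behaved quotients}, thesis; arXiv:1803.08417.

\bibitem{BM} B.~Blum-Smith and S.~Marques, \emph{When are permutation invariants
Cohen-Macaulay over all fields?}, Algebra Number Theory \textbf{12} (2018),
1787--1821.

\bibitem{Br} K.~S. Brown, \emph{Cohomology of groups}, Graduate Texts in Math.
\textbf{87}, Springer, 1982.

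\bibitem{BH} W.~Bruns and J.~Herzog, \emph{Cohen-Macaulay rings}, revised ed.,
Cambridge Univ. Press, 1998.

\bibitem{CGHSW} H.~E.~A. Campbell, A.~V. Geramita, I.~P. Hughes, R.~J. Shank and
D.~L. Wehlau, \emph{Non-Cohen-Macaulay vector invariants and a Noether number for
a Gorenstein ring of invariants}, Canad. Math. Bull. \textbf{42} (1999),
155--161.

\bibitem{CW} H.~E.~A. Campbell and D.~L. Wehlau, \emph{When are permutation
invariants Cohen-Macaulay?}, arXiv:2308.09056.

\bibitem{ES} G.~Ellingsrud and T.~Skjelbred, \emph{Profondeur d'anneaux
d'invariants en caract\'eristique $p$}, Compositio Math. \textbf{41} (1980),
233--244.

\bibitem{GS} A.~M. Garsia and D.~Stanton, \emph{Group actions on Stanley-Reisner
rings and invariants of permutation groups}, Adv. Math. \textbf{51} (1984),
107--201.

\bibitem{GK} N.~Gordeev and G.~Kemper, \emph{On the branch locus of quotients by
finite groups and the depth of the algebra of invariants}, J. Algebra
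\textbf{268} (2003), 22--38.

\bibitem{Ho} M.~Hochster, \emph{Rings of invariants of tori, Cohen-Macaulay rings
generated by monomials, and polytopes}, Ann. of Math. \textbf{96} (1972),
318--337.

\bibitem{Ke1} G.~Kemper, \emph{Die Cohen-Macaulay-Eigenschaft in der modularen
Invariantentheorie}, Habilitationsschrift, Universit\"at Heidelberg, 1999.

\bibitem{Ke2} G.~Kemper, \emph{On the Cohen-Macaulay property of modular
invariant rings}, J. Algebra \textbf{215} (1999), 330--351.

\bibitem{Ke3} G.~Kemper, \emph{The depth of invariant rings and cohomology}, with
an appendix by K.~Magaard, J. Algebra \textbf{245} (2001), 463--531.

\bibitem{Ke4} G.~Kemper, \emph{Loci in quotients by finite groups, pointwise
stabilizers and the Buchsbaum property}, J. Reine Angew. Math. \textbf{547}
(2002), 69--96.

\bibitem{Ke5} G.~Kemper, \emph{Invariant theory: a third lease of life},
arXiv:2403.12709.

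\bibitem{La1} C.~Lange, \emph{Characterization of finite groups generated by
reflections and rotations}, J. Topol. \textbf{9} (2016), 1109--1129;
arXiv:1509.06771.

\bibitem{La2} C.~Lange, \emph{When is the underlying space of an orbifold a
manifold?}, Trans. Amer. Math. Soc. \textbf{372} (2019), 2799--2828;
arXiv:1307.4875.

\bibitem{LM} C.~Lange and M.~A. Mikhailova, \emph{Classification of finite
groups generated by reflections and rotations}, Transform. Groups \textbf{21}
(2016), 1155--1201.

\bibitem{Lo} M.~Lorenz, \emph{On the Cohen-Macaulay property of multiplicative
invariants}, Trans. Amer. Math. Soc. \textbf{358} (2006), 1605--1617;
arXiv:math/0312302.

\bibitem{LP} M.~Lorenz and J.~Pathak, \emph{On Cohen-Macaulay rings of
invariants}, J. Algebra \textbf{245} (2001), 247--264.

\bibitem{Re} V.~Reiner, \emph{Quotients of Coxeter complexes and
$P$-partitions}, Mem. Amer. Math. Soc. \textbf{95} (1992), no.~460.

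\bibitem{Sj} D.~Sjerve, \emph{Homology spheres which are covered by spheres},
J. London Math. Soc. (2) \textbf{6} (1973), 333--336.

\bibitem{Sw} R.~G. Swan, \emph{The $p$-period of a finite group}, Illinois J.
Math. \textbf{4} (1960), 341--346.

\end{thebibliography}

\end{document}
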